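\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\boM{{\cal M}}
\def\boP{{\cal P}}
\def\eps{\varepsilon}
\def\cqfd{\hfill$\Box$}
\def\Res{{\rm Res}}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\title{A counterexample to the infinite topology conjecture for minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
Which surfaces of infinite topology can be properly embedded in $\R^3$ as
minimal surfaces? In this paper we disprove the conjectured answer, and we give
the correct one for all surfaces with at most two non-annular ends.

\medskip

Our surfaces are connected, orientable and without boundary. An end is
{\em simple} if it is isolated in the space of ends, and is a {\em limit end}
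otherwise. It has {\em genus zero} if it has a planar neighborhood, and
{\em infinite genus} otherwise. A simple end of genus zero is called
{\em annular}. Let me recall what is known about properly embedded minimal
surfaces of infinite topology.
\begin{enumerate}
\item {\em Obstructions.} The ends are ordered by height \cite{fm}. By a theorem
of Collin, Kusner, Meeks and Rosenberg \cite{ckmr}, only the top and bottom ends
can be limit ends. Meeks, P\'erez and Ros \cite{mpr2} proved that there is no
example with finite genus and exactly one limit end.
\item {\em Examples with one end.} The simplest is Scherk's singly periodic
surface.
\item {\em Examples with two limit ends.} These were found by Riemann, by
Callahan, Hoffman and Meeks \cite{chm}, and by Hauswirth and Pacard \cite{hp}.
Morabito and Traizet \cite{mt} obtained every finite genus, as well as examples
in which just one of the two limit ends has infinite genus. In all of them the
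simple ends are annular.
\item {\em Examples with one limit end.} Traizet \cite{tr} constructed a surface
with one limit end, of infinite genus, whose other ends are catenoidal.
\end{enumerate}
The Infinite Topology Conjecture of Meeks (Conjecture 1.3 in \cite{mprb})
predicts that a surface of infinite topology has a proper minimal embedding if
and only if it has at most two limit ends and, if there is exactly one, this
limit end has infinite genus. We prove
\begin{theorem}
\label{th1}
Let $S$ be a surface of infinite topology with at most two non-annular ends.
Then $S$ admits a proper minimal embedding in $\R^3$ if and only if it has
infinite genus or two limit ends.
\end{theorem}
The genus need not accumulate at the limit end, so we obtain
\begin{corollary}
There is a properly embedded minimal surface in $\R^3$ with exactly one limit
end, and this end has genus zero. In particular, the Infinite Topology
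Conjecture is false.
\end{corollary}
Theorem \ref{th1} also provides surfaces of infinite genus with any finite
number of ends. To my knowledge, none was known with more than one end. For
instance, both surfaces of infinite genus with two ends occur, whereas the only
example of finite topology with two ends is the catenoid \cite{col,sch}.

The theorem says nothing about surfaces with three or more non-annular ends.
A proper minimal embedding of such a surface would have a middle end of infinite
genus. I do not settle whether this can happen.

\medskip

Traizet asked in \cite{tr} whether his construction can be tuned to give bounded
curvature, and showed that it cannot. This is not forced by the topology:
\begin{theorem}
\label{th2}
There is a properly embedded minimal surface in $\R^3$ with bounded Gaussian
curvature and exactly one limit end. Two of its simple ends are catenoidal and
the others are planar.
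\end{theorem}

Here is the idea behind the counterexample. Take a Riemann example which looks
like a stack of planes joined by small necks. Bend the ends of its upper half
upwards, with logarithmic growths which decrease quickly to zero. Each of these
ends then crosses all the ends above it, along very large circles. Replace each
circle by a ring of tiny catenoidal necks. The ends of the upper half merge into
one simple end of infinite genus, and the lower half keeps genus zero.

Rings of necks and the balancing condition come from Traizet's work
\cite{tr1,tr}, and infinite chains of necks from \cite{mt}. Finitely many coaxial
catenoids were desingularized by Kapouleas \cite{kap}, and the possibility of
doing this for infinitely many is raised in \cite{tr}. Our difficulty is that we
are not free to push each new ring very far away. The ratio between the radii of
the successive circles along an end stays bounded, while the number of necks in
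a ring has to tend to infinity. So we open all the necks at once. The key estimate says that
a ring responds to an exterior perturbation by a perturbation of comparable
size, whatever the number of its necks.

\section{Main result}
\label{section-main}
Throughout the paper, $\eps=10^{-3}$. Let $N\in\{1,2\}$, and let $J$ be either
$\Z$ or $\{j\in\Z: j\geq j_0\}$ with $j_0\leq 0$. For $j\in J$, consider numbers
$T_j\in[\frac12,2]$ and $P_j\neq 0$, where $P_j$ is real if $N=1$, and real or
imaginary if $N=2$. They stand for $N$ necks of size $T_j$, placed at the roots
of $z^N=P_j^N$, between the planes number $j$ and $j+1$. If $J\neq\Z$ we put
$T_{j_0-1}=0$ and omit the terms involving $P_{j_0-1}$. Define
$$c_j=N(T_{j-1}-T_j),\qquad
f_j(z)=Nz^{N-1}\left(\frac{T_{j-1}}{z^N-P_{j-1}^N}-\frac{T_j}{z^N-P_j^N}\right).$$
\begin{definition}
These data form a {\em balanced chain} if
\begin{enumerate}
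\item $P_j^N\neq P_{j-1}^N$ for all $j$, and $c_j=O(\eps^{|j|})$,
\item $P_j-P_{j-1}$ has a non-zero limit as $j\to+\infty$, and also as
$j\to-\infty$ if $J=\Z$,
\item for all $j\in J$,
\begin{equation}
\label{eq-balanced}
\Res_{P_j}f_j^2+\Res_{P_j}f_{j+1}^2=0.
\end{equation}
\end{enumerate}
\end{definition}
By point 2, $|P_j|$ is comparable to $1+|j|$, and the points $P_j$ eventually
stay on one axis at each end of $J$. We use three kinds of chains. In each case
we split $J$ as $J^-\cup J^0\cup J^+$.
\begin{itemize}
\item[A.] The sequence $(c_j)$ is non-decreasing. Then $J^0=J$.
\item[B.] $T_0=1$, $c_j=\eps^j$ for $j\geq 1$, and $(c_j)_{j\leq 0}$ is
non-decreasing and non-positive. Then $J^+=\{j\geq 1\}$ and $J^-=\emptyset$.
\item[C.] $J=\Z$, $T_0=1$, and for some integer $e\geq 0$ we have
$c_j=-c_{1-e-j}=\eps^j$ for $j\geq 1$ and $c_j=0$ for $-e<j\leq 0$.
Then $J^+=\{j\geq 1\}$ and $J^-=\{j\leq -e\}$.
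\end{itemize}
\begin{theorem}
\label{th3}
For every balanced chain of kind A, B or C, there is a properly embedded minimal
surface $M$ in $\R^3$ whose ends are the following.
\begin{enumerate}
\item For each $j\in J^0$, an annular end with logarithmic growth $2c_j$.
\item A top end. If $J^+\neq\emptyset$, it is a simple end of infinite genus.
Otherwise it is a limit end, of genus zero if $N=1$ and of infinite genus if
$N=2$.
\item If $J=\Z$, a bottom end, described in the same way in terms of $J^-$.
\end{enumerate}
For a chain of kind A, the Gaussian curvature of $M$ is bounded.
\end{theorem}
The proof occupies sections \ref{section-nodes} and \ref{section-construction}.

\section{Proof of theorems 1 and 2}
We first need balanced chains. We take $T_j=1$ for $j\geq 0$ in kind A, and
$T_j=1$ for $j\leq 0$ in kinds A and B, with one exception: if $J\neq\Z$ and
$j_0<0$, we take $T_{j_0}=\frac23$. The remaining $T_j$ are determined by the
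$c_j$, and lie in $[0.99,1]$. We use $J\neq\Z$ only with $N=2$. In the exceptional
case $(c_j)_{j\leq 0}$ begins with $-\frac43,-\frac23$ and then vanishes, so it
is non-decreasing as required.

\medskip

For $N=1$, let $P_0=\frac12$ and $P_j-P_{j-1}=T_{j-1}T_j$. The two residues in
\eqref{eq-balanced} are $-2$ and $2$, and we have a balanced chain.

For $N=2$, write
$$P_{j+1}^2=P_j^2\left(1+\frac{T_jT_{j+1}}{Y_j}\right).$$
After multiplication by $P_j/4$, equation \eqref{eq-balanced} becomes
$$Y_j=Y_{j-1}+T_{j-1}T_j-\frac12T_j^2,$$
with $Y_{j_0-1}=0$ if $J\neq\Z$. We need a solution with
$Y_j\notin\{0,-T_jT_{j+1}\}$. If $J=\Z$, take $Y_0=\frac14$. Then
$Y_j=\frac14+\frac j2$ for $j\leq 0$, and $Y_j>0$ for $j\geq 0$. If $J\neq\Z$, then
$$Y_{j_0}=-\frac12T_{j_0}^2,\qquad
Y_{j_0+1}=-\frac12(T_{j_0}-T_{j_0+1})^2,$$
and the following terms are positive. This is suitable provided
$T_{j_0}\neq T_{j_0+1}$, which holds in kind B, and in kind A if $j_0<0$.
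We take $P_0=1$ and each $P_j$ on the positive real or imaginary axis. As
$j\to\pm\infty$, $T_j$ converges exponentially fast, so
$Y_j/(T_jT_{j+1})=\frac j2+O(1)$ and $P_{j+1}/P_j=1+\frac1j+O(j^{-2})$. Hence
$P_j/j$ and $P_j-P_{j-1}$ have non-zero limits, and the chain is balanced.

\medskip

We now prove theorem \ref{th1}. A surface of infinite topology and finite genus
has a limit end, so the condition is necessary by \cite{mpr2}. Conversely, a
surface is determined by its genus, its space of ends, and the subset of ends of
infinite genus \cite{ri}. So the following table lists all the surfaces that we
have to realize. Here ${\sf S}$ denotes a simple end of infinite genus, and
${\sf L}_0$, ${\sf L}_\infty$ denote limit ends of genus zero and of infinite
genus.
\begin{center}
\begin{tabular}{lll}
non-annular ends & annular ends & example\\
\hline
${\sf S}$ & $0$ & Scherk's surface\\
${\sf S}$ & $e\geq 1$ & kind B, $N=2$, $j_0=1-e$\\
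${\sf L}_\infty$ & $\infty$ & kind A, $N=2$, $j_0=-1$ (or \cite{tr})\\
${\sf S},{\sf S}$ & $e\geq 0$ & kind C, $N=1$\\
${\sf S},{\sf L}_0$ & $\infty$ & kind B, $N=1$, $J=\Z$\\
${\sf S},{\sf L}_\infty$ & $\infty$ & kind B, $N=2$, $J=\Z$\\
${\sf L}_\infty,{\sf L}_\infty$ & $\infty$ & kind A, $N=2$, $J=\Z$ (or \cite{chm})\\
${\sf L}_\infty,{\sf L}_0$ & $\infty$ & \cite{mt}\\
${\sf L}_0,{\sf L}_0$, any finite genus & $\infty$ & Riemann, \cite{hp,mt}
\end{tabular}
\end{center}
The fifth line is the corollary, and the third line proves theorem \ref{th2}.
\cqfd

\section{Opening nodes}
\label{section-nodes}
In this section we reduce the construction of a minimal surface with infinitely
many small necks to four equations per neck. We use the spinor form of the
Weierstrass Representation (see \cite{ks}). If $a$ and $b$ are holomorphic
functions of $z$ without common zeros, then
\begin{equation}
\label{eq-weierstrass}
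d\Pi=a^2dz-\overline{b^2dz},\qquad du=2\,\Re(ab\,dz)
\end{equation}
locally defines a minimal immersion $(\Pi,u)$ in $\C\times\R$, with metric
$(|a|^2+|b|^2)|dz|$. The advantage of spinors is that there are no zeros to
match. We construct them by a sewing series, as is done for Szeg\H{o} kernels
\cite{tz}.

\subsection{The spinors}
For each $j\in J$ take a copy $\C_j$ of the complex plane, called a {\em sheet}.
A {\em neck of level $j$} is given by non-zero points $p\in\C_j$ and
$p'\in\C_{j+1}$, called its {\em feet}, and numbers $\sigma\in\C^*$ and $\tau>0$.
We label feet by $\nu$ or $\mu$, and $\nu'$ is the other foot of the same neck.
We set
$$(p_\nu,\sigma_\nu,\tau_\nu)=\left\{\begin{array}{ll}
(p,-\sigma,-\tau)&\mbox{for the lower foot,}\\
(p',\overline\sigma,\tau)&\mbox{for the upper foot.}\end{array}\right.$$
Sums over $\mu$ always run over the feet in the sheet under consideration.
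We assume the following.
\begin{itemize}
\item[(H1)] Each neck has numbers $\rho_\nu=\rho_{\nu'}$ and
$\kappa_\nu=\kappa_{\nu'}$, with $\sup\kappa_\nu$ small. The disks
$|z-p_\nu|\leq\rho_\nu$ are disjoint, and in each of them
$$\frac{|\sigma_\nu|}{\rho_\nu}+\sum_{\mu\neq\nu}\frac{|\sigma_\mu|}{|z-p_\mu|}
\leq\kappa_\nu.$$
\item[(H2)] We have $|\sigma-\tau|\leq\tau/2$ for each neck, and
$\sum|\sigma_\mu|$ is bounded independently of the sheet. In each sheet the feet
have no accumulation point, and there are arbitrarily large $R$ with no foot in
$R/2<|z|<2R$.
\end{itemize}
Write $w=z-p_\nu$ and $w'=z'-p_{\nu'}$. Remove the disks $|w|\leq|\sigma_\nu|/2$,
and identify the annuli $|\sigma_\nu|/2<|w|<2|\sigma_\nu|$ at the two feet of each
neck by
$$w\,\overline{w'}=\sigma_\nu^2.$$
This gives a Riemann surface $\Sigma$, with coordinate $z$ on even sheets and
$\overline z$ on odd ones. For $\psi=(a,b)\in\C^2$, let
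$\psi^*=(-\overline b,\overline a)$.
\begin{lemma}
\label{lemma-spinor}
There is a function $\psi=(a,b)$, holomorphic in $z$ on each sheet minus the
disks $|w|<|\sigma_\nu|/4$, such that at identified points
\begin{equation}
\label{eq-gluing}
\psi(z)=\frac{\sigma_\nu}{w}\,\psi(z')^*.
\end{equation}
It satisfies $|\psi-(1,0)|\leq 2\sum|\sigma_\mu|/|z-p_\mu|$ everywhere, and
\begin{equation}
\label{eq-near-neck}
\psi=\left(1,\frac{\sigma_\nu}{w}\right)+O(\kappa_\nu)
\qquad\mbox{for }|\sigma_\nu|/4\leq|w|\leq\rho_\nu.
\end{equation}
\end{lemma}
Proof. Consider a uniformly bounded family of holomorphic maps $\psi_\nu$ from
the disks $|w|<\rho_\nu$ to $\C^2$. The function
$$S_\nu(z)=\frac{\sigma_\nu}{w}\,
\psi_{\nu'}\left(p_{\nu'}+\overline{\sigma_\nu^2/w}\right)^*$$
is holomorphic for $|w|\geq|\sigma_\nu|/4$. By (H1), the system
$$\psi_\nu=(1,0)+\sum_{\mu\neq\nu}S_\mu$$
is the fixed point equation of a contraction for the sup norm. Its unique bounded
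solution satisfies $|\psi_\nu|\leq 2$ and $|\psi_\nu-(1,0)|\leq 2\kappa_\nu$.
Let $\psi=(1,0)+\sum S_\mu$. Near $p_\nu$ we have $\psi=\psi_\nu+S_\nu$, and the
estimates follow. Finally, since $\psi^{**}=-\psi$ and
$\sigma_\nu\overline{\sigma_{\nu'}}=-w\overline{w'}$,
$$\frac{\sigma_\nu}{w}\psi(z')^*
=S_\nu(z)+\frac{\sigma_\nu\overline{\sigma_{\nu'}}}{w\overline{w'}}\psi_\nu(z)^{**}
=S_\nu(z)+\psi_\nu(z).$$
\cqfd

\subsection{The equations}
By \eqref{eq-gluing}, at identified points we have
$$a^2dz=-\overline{b^2dz'},\qquad b^2dz=-\overline{a^2dz'},\qquad
ab\,dz=\overline{ab\,dz'}.$$
So the forms \eqref{eq-weierstrass} are well defined on $\Sigma$. Write
$\Res_\nu$ for $\frac1{2\pi i}$ times the integral on $|w|=|\sigma_\nu|$, and let
$\phi_\nu=\Res_\nu\, b^2$. The identification preserves the orientation of these
circles, so
$$\Res_\nu(ab)=-\overline{\Res_{\nu'}(ab)},\qquad
\Res_\nu\, a^2=\overline{\phi_{\nu'}}.$$
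By \eqref{eq-near-neck},
\begin{equation}
\label{eq-residues}
\Res_\nu(ab)=\sigma_\nu(1+O(\kappa_\nu)),\qquad \phi_\nu=O(|\sigma_\nu|).
\end{equation}
The functions $ab$, $a^2-1$ and $b^2$ tend to zero on the circles $|z|=R$ of
(H2). By Cauchy's formula, each is the sum of its principal parts at the feet of
the sheet. They are bounded on $|w|=|\sigma_\mu|/4$, so a principal part deprived
of its term in $1/w$ is $O(|\sigma_\mu|^2/|w|^2)$ for $|w|\geq|\sigma_\mu|/2$.
Let $A_\mu$, $B_\mu$, $C_\mu$ be the primitives of these three remainders which
vanish at infinity. They are $O(|\sigma_\mu|^2/|w|)$ and have mean zero on circles
centered at $p_\mu$. Given real numbers $H_j$, define on $\C_j$
\begin{eqnarray}
\label{eq-u}
u_j(z)&=&H_j+2\sum\tau_\mu\log|1-z/p_\mu|+2\,\Re\sum A_\mu(z),\\
\label{eq-Pi}
\Pi_j(z)&=&z-2\sum\overline{\phi_\mu}\log|1-z/p_\mu|
+\sum\left(B_\mu(z)-\overline{C_\mu(z)}\right).
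\end{eqnarray}
Let $[u]_\nu$ and $[\Pi]_\nu$ be their means on the circle $|w|=|\sigma_\nu|$.
For each neck we want
\begin{itemize}
\item[(E1)] $\Res_\nu(ab)=\tau_\nu$,
\item[(E2)] $\phi_\nu+\phi_{\nu'}=0$,
\item[(E3)] $[\Pi]_\nu=[\Pi]_{\nu'}$,
\item[(E4)] $[u]_\nu=[u]_{\nu'}$.
\end{itemize}
Under (E1) and (E2), the map $(\Pi_j,u_j)$ satisfies \eqref{eq-weierstrass}. Under
(E3) and (E4), these maps agree on the identified annuli. Moreover $a$ is
everywhere close to $1$. Indeed, outside the disks of (H1) the subharmonic
function $\sum|\sigma_\mu|/|z-p_\mu|$ is at most $\sup\kappa_\nu$, and inside we
have \eqref{eq-near-neck}. {\em So a solution of (E1)--(E4) gives a minimal
immersion of $\Sigma$.}

\medskip

We need approximate values for the terms of these equations. Let
$\Gamma_{\nu\nu}=\log|\sigma_\nu/p_\nu|$ and
$\Gamma_{\nu\mu}=\log|1-p_\nu/p_\mu|$ for $\mu\neq\nu$. Then
\begin{equation}
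\label{eq-means}
[u]_\nu=H_j+2\sum\tau_\mu\Gamma_{\nu\mu}+O(\kappa_\nu),\qquad
[\Pi]_\nu=p_\nu-2\sum\overline{\phi_\mu}\,\Gamma_{\nu\mu}+O(\kappa_\nu).
\end{equation}
If (E1) holds for all necks, we also have
\begin{equation}
\label{eq-force}
\phi_\nu=2\tau_\nu\sum_{\mu\neq\nu}\frac{\tau_\mu}{p_\nu-p_\mu}
+O(\rho_\nu\kappa_\nu^3).
\end{equation}
Indeed, on the circle $|w|=\rho_\nu$ we have $a=1+O(\kappa_\nu)$,
$b=O(\kappa_\nu)$ and $ab=\sum\tau_\mu/(z-p_\mu)+O(\kappa_\nu^2)$. Hence
$b^2=(\sum\tau_\mu/(z-p_\mu))^2+O(\kappa_\nu^3)$, and we integrate.

\section{Proof of theorem 3}
\label{section-construction}
We place necks near the points $DP_j$, where $D$ is a large number, and we add
infinitely many rings of necks between any two consecutive sheets of $J^+$, and
likewise of $J^-$. The equations are solved by the Schauder--Tychonoff theorem.

We only describe the rings of $J^+$. Those of $J^-$ are defined and treated in
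the same way, upside down, and no sheet carries rings of both families. In kind
A there are no rings. Constants depend only on the chain, and $o(1)$ denotes a
quantity which tends to zero as $D\to\infty$, uniformly in all indices and
parameters. We write $\Lambda=\log D$, and we put $j_0=0$ when $J=\Z$.

\subsection{The parameters}
\label{section-parameters}
{\em The chain.} Let $\theta_j\in\{1,i\}$ be such that $P_j\in\theta_j\R$.
At level $j$ we put a neck with $\tau=T_j$ and feet
$$p_j=D(P_j+\theta_jy_j),\qquad p'_j=D(P_j+\theta_jy'_j).$$
If $N=2$ we add the neck with feet $-p_j$ and $-p'_j$. We set
$y_{j_0}=y'_{j_0-1}=0$ and take as parameters the real numbers
$$x_j=y_j-y'_{j-1}\quad(j\neq j_0),\qquad x'_j=y'_j-y_j,$$
all in $[-\eta,\eta]$. Here $\eta>0$ is small and independent of $D$. In each
sheet, the moduli of these feet and their mutual distances are those of the
balanced chain multiplied by $D(1+O(\eta))$.

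\medskip\noindent
{\em The heights.} We set $H_0=0$. The differences $h_j=H_{j+1}-H_j$ are
parameters, with $|h_j-4T_j\Lambda|\leq\Lambda/2$. In particular
$3\Lambda\leq h_j\leq 5\Lambda$ for $j\in J^+$.

\medskip\noindent
{\em The rings.} For each pair $\alpha=(k,j)$ of positive integers there is a
ring of $m_\alpha$ necks of level $j$. Define
$$m_\alpha=\eps^{-3(k+j)},\qquad \bar t_\alpha=j\eps^{-k}\Lambda,\qquad
\lambda_\alpha=e^{-\bar t_\alpha/4}.$$
When dealing with the ring $\alpha$, we write $O^*(x)$ for a quantity bounded by
$(m_\alpha\Lambda)^Cx$. Since $\bar t_\alpha\geq(k+j)\Lambda$, we have
$O^*(\lambda_\alpha^c)=o(1)$ for every $c>0$.

Let $m=m_\alpha$ and $\omega=e^{2\pi i/m}$. For $n\in\Z/m\Z$, the $n$-th neck of
the ring has
$$\tau_n=\tau_\alpha(1+s_n),\qquad p_n=R_\alpha\omega^ne^{\zeta_n},\qquad
p'_n=p_n+v_n.$$
The numbers $\tau_\alpha$ and $R_\alpha$ are defined in section
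\ref{section-rings}. The parameters are the $v_n\in\C$, with
$|v_n|\leq1/\lambda_\alpha$, and $X_\alpha=(s_n,\zeta_n)_n\in(\R\times\C)^m$.
We constrain $X_\alpha$ through its Fourier coefficients:
\begin{equation}
\label{eq-box}
\left|\frac1m\sum_n(s_n,\Re\zeta_n,\Im\zeta_n)\,\omega^{-qn}\right|
\leq\eps^{-k}\lambda_\alpha\qquad\mbox{for all }q.
\end{equation}
So $X_\alpha=O^*(\lambda_\alpha)$.

\medskip\noindent
{\em The numbers $\sigma$.} Every neck has a parameter $\xi\in\C$ with
$|\xi|\leq\frac12$, and $\sigma=\tau(1+\xi)$.

\medskip\noindent
{\em Symmetries.} We require the set of necks $(p,p',\sigma,\tau)$ to be invariant
under conjugation, which acts on a ring by $n\mapsto-n$. If $N=2$, we also require
invariance under $(p,p')\mapsto(-p,-p')$, which acts by $n\mapsto n+m/2$. These are
linear conditions on the parameters. By uniqueness in the proof of lemma
\ref{lemma-spinor}, they imply $\psi(\overline z)=\overline{\psi(z)}$ and, if
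$N=2$, that $a$ is even and $b$ is odd. So $u_j$, $\Pi_j$ and the equations have
the corresponding symmetries.

\medskip

The set $\boP$ of all parameters is a countable product of compact convex sets
of finite dimension. We give it the product topology.

\subsection{Position of the rings}
\label{section-rings}
Two rings are called {\em neighbors} if they have feet in a common sheet. In the
order of increasing $\bar t$, the rings with feet in $\C_j$ are
$$(1,j-1),\ (1,j),\ (2,j-1),\ (2,j),\ \cdots$$
(rings of level $0$ are omitted). Between two consecutive rings, $u_j$ is
close to the following affine function of $t=\log|z|$:
\begin{equation}
\label{eq-line}
H_j+2\sum\tau_\mu(t-\log|p_\mu|),
\end{equation}
where the sum is restricted to the feet of the chain and of the preceding rings.
We call this function a {\em line}. The line of $\C_j$ before the first ring is
\begin{equation}
\label{eq-first-line}
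L_j(t)=H_j+2c_j(t-\Lambda)+O(1).
\end{equation}
We will see that a ring exchanges the lines of its two sheets, up to a small
change. So we let the two lines exchange their names at each ring. With this
convention, just before the ring $\alpha=(k,j)$ the sheet $\C_j$ carries $L_k$ and
$\C_{j+1}$ carries $L_{k+j}$. Write, at this stage,
$$L_{k+j}(t)-L_k(t)=\chi-2\gamma t.$$
We define $\tau_\alpha$ and $R_\alpha=e^{t_\alpha}$ by
\begin{equation}
\label{eq-central}
\tau_\alpha=\frac{\gamma}{m_\alpha-1},\qquad
\chi-2\gamma t_\alpha=4\tau_\alpha\left(t_\alpha-\log(m_\alpha\tau_\alpha)\right).
\end{equation}
This is an induction on $(k+j,k)$ in lexicographic order, so $\tau_\alpha$ and
$t_\alpha$ depend on finitely many parameters.
\begin{lemma}
\label{lemma-rings}
For $D$ large, the following holds on all of $\boP$.
\begin{enumerate}
\item At every stage, the slope of $L_l$ is within $\eps^{l+1}$ of $2\eps^l$, and
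$|L_l(0)-H_l|\leq\Lambda/100$.
\item $0.98\,\eps^k\leq m_\alpha\tau_\alpha\leq1.02\,\eps^k$ and
$1.4\,\bar t_\alpha\leq t_\alpha\leq2.6\,\bar t_\alpha$.
\item If $\alpha$, $\beta$ are neighbors and $\bar t_\beta>\bar t_\alpha$, then
$t_\beta-t_\alpha\geq\bar t_\beta-\bar t_\alpha$.
\end{enumerate}
\end{lemma}
Proof. Assume that point 1 holds just before the ring $\alpha=(k,j)$, and let
$l=k+j$. Then $|\gamma\eps^{-k}-1|\leq 0.01$ and
$2.98\,j\Lambda\leq\chi\leq5.02\,j\Lambda$. This gives point 2. Up to affine
functions with coefficients $O^*(\lambda_\alpha)$, the ring subtracts
$2m_\alpha\tau_\alpha(t-t_\alpha)$ from the lower line and adds it to the upper
one. By \eqref{eq-central}, the new lower and upper lines are $L_l-\ell$ and
$L_k+\ell$, with the same error, where
$$\ell(t)=2\tau_\alpha(t+t_\alpha)-4\tau_\alpha\log(m_\alpha\tau_\alpha).$$
Now $\tau_\alpha\leq\eps^{3l}$ and $2\tau_\alpha t_\alpha\leq6l\eps^{3l}\Lambda$.
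So the ring changes the slopes of $L_k$ and $L_l$ by at most $\eps^{2l}$, and their
values at $0$ by at most $\eps^{2l}\Lambda$. Any two lines meet at exactly one
ring, and
$$(l-1)\eps^{2l}+\sum_{l'>l}\eps^{2l'}\leq\eps^{l+1}\qquad\mbox{for all }l\geq1.$$
Together with \eqref{eq-first-line}, this proves points 1 and 2 by induction.

Consider the line $L_k$ between the rings $(k,j)$ and $(k,j+1)$. By what precedes,
its value at $t_{(k,j)}$ is within $\Lambda/50$ of $H_{k+j}$, and its value at
$t_{(k,j+1)}$ is within $\Lambda/50$ of $H_{k+j+1}$. Its slope is positive and
at most $2.01\,\eps^k$, so $t_{(k,j+1)}-t_{(k,j)}\geq\eps^{-k}\Lambda$. This is
point 3 for neighbors with the same $k$. For other neighbors
$\bar t_\beta\geq500\,\bar t_\alpha$, and point 3 follows from point 2.
\cqfd

\medskip

In particular $R_\alpha\geq\lambda_\alpha^{-4}$, and the rings with feet in
$\C_j$ have radius at least $D^{500j}$. The hypotheses (H1) and (H2) therefore
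hold, with
$$\rho_\nu=cD,\quad\kappa_\nu=O(1/D)\quad\mbox{in the chain},$$
$$\rho_\nu=R_\alpha/m_\alpha,\quad\kappa_\nu=O^*(1/R_\alpha)\quad
\mbox{in the ring }\alpha,$$
for a small constant $c>0$. In a given sheet, the series $\sum|\sigma_\mu|$
converges and the feet go to infinity uniformly on $\boP$. So each Picard iterate
in lemma \ref{lemma-spinor} depends continuously on the parameters. The iterates
converge uniformly, so all terms of (E1)--(E4) are continuous on $\boP$.

\subsection{A fixed point problem}
In the chain, write $\phi_j$ and $\phi'_j$ for the values of $\phi_\nu$ at $p_j$ and
$p'_j$. Equation (E2) reads $F_j=0$, where
$$F_j=D\theta_j(\phi_j+\phi'_j)$$
is real by symmetry. Let $F_j^0$ be the value of $F_j$ given by \eqref{eq-force}
when the rings and the error term are ignored. It is a function of the parameters
$x$ and $x'$. It vanishes when they vanish, by \eqref{eq-balanced}, and it is
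$O(\delta)$ when those on which it depends are at most $\delta$.

If $j\geq j_0$, then $F_j^0$ depends on the $x_l$ with $j_0<l\leq j+1$ and the
$x'_l$ with $j_0\leq l\leq j$. It depends on $x_{j+1}$ only through the term
$$-2ND\theta_jT_jT_{j+1}\frac{(p'_j)^{N-1}}{(p'_j)^N-p_{j+1}^N}.$$
So $|\partial F_j^0/\partial x_{j+1}|$ is bounded below by a positive constant.
If $j<j_0$, the same holds for $\partial F_j^0/\partial x_j$. In both cases we
denote by $\pm_j$ the sign of this derivative.

In the ring $\alpha$, let $\nu$ be the lower foot of the $n$-th neck. Equations
(E2) and (E4) read $E_n=G_n=0$, where
$$E_n=\frac{p_n(\phi_\nu+\phi_{\nu'})}{4\tau_n\tau_\alpha},\qquad
G_n=\frac{[u]_{\nu'}-[u]_\nu}{4\tau_\alpha}.$$
We will compare them with the following functions of $X_\alpha$:
\begin{eqnarray*}
E_n^0&=&-\frac{m-1}2+\sum_{n'\neq n}(1+s_{n'})\frac{p_n}{p_n-p_{n'}},\\
G_n^0&=&\frac{\chi}{4\tau_\alpha}-\frac{m-1}2\log|p_n|
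+\sum_{n'\neq n}(1+s_{n'})\log\left|1-\frac{p_n}{p_{n'}}\right|
+(1+s_n)\log\frac{\tau_n}{|p_n|}.
\end{eqnarray*}
They vanish at $X_\alpha=0$, by \eqref{eq-central}. Let $\boM_\alpha$ be the
differential of $(\Re E^0,\Im E^0,G^0)$ at $0$, extended to complex vectors by
linearity. The next lemma is proven in appendix \ref{appendixA}.
\begin{lemma}
\label{lemma-matrix}
For $D$ large, $\boM_\alpha$ is invertible on vectors with the symmetries of
section \ref{section-parameters}, and $\boM_\alpha^{-1}=O^*(1)$. Moreover, for
$1\leq q<m/2$, the sequence $(\pm q,-iq,1)\,\omega^{qn}$ is the image of a unique
sequence of the form $Z\omega^{qn}$, $Z\in\C^3$, and $Z=O(q/m)$.
\end{lemma}
We now define a map $\Phi:\boP\to\boP$. With $\nu$ the lower foot of the neck
concerned, make the substitutions
$$\begin{array}{ll}
\xi\mapsto\xi+1-\Res_\nu(ab)/\tau_\nu,\qquad&
h_j\mapsto h_j-([u]_{\nu'}-[u]_\nu),\\[1mm]
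x'_j\mapsto x'_j-([\Pi]_{\nu'}-[\Pi]_\nu)/(D\theta_j),\qquad&
v_n\mapsto v_n-([\Pi]_{\nu'}-[\Pi]_\nu),\\[1mm]
x_{j+1}\mapsto x_{j+1}-(\pm_jF_j)\quad(j\geq j_0),&
x_j\mapsto x_j-(\pm_jF_j)\quad(j<j_0),\\[1mm]
X_\alpha\mapsto X_\alpha-\boM_\alpha^{-1}(\Re E,\Im E,G).&
\end{array}$$
They respect the symmetries. Then project each new value to the nearest point of
the corresponding factor of $\boP$. The map $\Phi$ is continuous, so it has a
fixed point by the Schauder--Tychonoff theorem.

\subsection{Solving the equations}
\begin{lemma}
For $D$ large, any fixed point of $\Phi$ solves (E1)--(E4).
\end{lemma}
Proof. If a new value lies in its factor before projection, then the
corresponding equation holds. We take the equations in turn, each step using the
previous ones.
\begin{itemize}
\item {\em Equation (E1) holds for all necks.}

By \eqref{eq-residues}, the new value of $\xi$ is $O(\kappa_\nu)$. So (E1) holds,
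$\sigma=\tau(1+O(\kappa_\nu))$, and we may use \eqref{eq-force}.

\item {\em Equations (E3) and (E4) hold in the chain, and $x'_j=o(1)$.}

By \eqref{eq-force}, $\phi_j$ and $\phi'_j$ are $O(1/D)$. We claim that
\begin{equation}
\label{eq-flux}
\phi_j+\phi'_{j-1}=O\left(D^{-1}(1+|j|)^{-3}\right).
\end{equation}
We may assume that $|j|$ is large. For a small constant $c$, the circle
$|z-p_j|=c|j|D$ in $\C_j$ surrounds $p_j$ and $p'_{j-1}$ but no other foot, and it
is at distance at least $c|j|D/2$ from all feet. The residues of $ab$ at $p_j$ and
$p'_{j-1}$ add up to $O(\eps^{|j|})$, and $p_j-p'_{j-1}=O(D)$. The same holds for
the opposite pair if $N=2$. Summing the principal parts, we find that $ab$, hence
$b$, is $O(D^{-1}j^{-2})$ on the circle. Integrating $b^2$ gives \eqref{eq-flux}.

Let $\nu$ be the foot $p_j$. Then $\Gamma_{\nu\nu}=-\Lambda-\log(1+|j|)+O(1)$.
We have $\Gamma_{\nu\mu}=-\log(1+|j|)+O(1)$ for the foot $p'_{j-1}$,
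$\Gamma_{\nu\mu}=O(1)$ for the other feet of the chain, and
$\Gamma_{\nu\mu}=O(1/D)$ for those of the rings. So \eqref{eq-means} and
\eqref{eq-flux} give
$$[u]_\nu=H_j+2T_j\Lambda+O(1),\qquad[\Pi]_\nu=p_j+O(\Lambda/D).$$
In the same way,
$$[u]_{\nu'}=H_{j+1}-2T_j\Lambda+O(1),\qquad[\Pi]_{\nu'}=p'_j+O(\Lambda/D).$$
The new values of $h_j$ and $x'_j$ are $4T_j\Lambda+O(1)$ and $o(1)$, as required.

\item {\em Equation (E2) holds in the chain.}

We treat $j\geq j_0$; the other direction is identical. By \eqref{eq-force},
$F_j=F_j^0+o(1)$. At a fixed point, $\pm_jF_j\,x_{j+1}\leq0$, and $F_j=0$ if
$|x_{j+1}|<\eta$. The properties of $F_j^0$ then give a constant $C_1$ such that
\begin{equation}
\label{eq-step}
|x_{j+1}|\leq C_1\max_{j_0<l\leq j}|x_l|+o(1),
\end{equation}
where an empty maximum is zero. So for any fixed $j_1$ and $D$ large, we have
$x_j=o(1)$ for $j_0<j\leq j_1$, and $F_j=0$ for $j_0\leq j<j_1$.

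To go further we use conservation of flux. Let $j\geq j_1$, with $j_1$ large, and
assume that $F_l=0$ for $j_1\leq l<j$. Then $\phi'_l=-\phi_l$ for these $l$, so by
\eqref{eq-flux}, $D\phi_l=D\phi_{j_1}+O(j_1^{-2})$ for $j_1\leq l\leq j$. On the other
hand, by \eqref{eq-force},
$$D\phi_l=\frac{-2T_{l-1}T_l}{P_l-P_{l-1}+\theta_lx_l}+O(1/l)+o(1).$$
Since $T_l$ and $P_l-P_{l-1}$ have non-zero limits and $x_{j_1}=o(1)$, we get
$|x_l|\leq\delta(j_1)+o(1)$ for $j_1\leq l\leq j$, where $\delta(j_1)\to0$ as
$j_1\to\infty$. Fix $j_1$ so that $C_1\delta(j_1)<\eta/2$. Then \eqref{eq-step}
gives $|x_{j+1}|<\eta$, so $F_j=0$, and we conclude by induction.

\item {\em Equation (E3) holds in the rings.}

For a foot $\nu$ of the ring $\alpha$, all the $\Gamma_{\nu\mu}$ are $O^*(1)$. By
\eqref{eq-residues} and \eqref{eq-means}, $[\Pi]_\nu=p_\nu+O^*(1)$. So the new value
of $v_n$ is $O^*(1)$, which is less than $1/\lambda_\alpha$.

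\item {\em Equations (E2) and (E4) hold in the rings.}

Fix $\alpha=(k,j)$, one of its two sheets, and the annulus
$R_\alpha/2<|z|<2R_\alpha$. There, the first two terms of \eqref{eq-u} add up to
the line \eqref{eq-line} preceding $\alpha$, plus the terms of the ring $\alpha$,
plus the harmonic function
$$W(z)=2\sum\tau_\mu\log\left|1-(z/p_\mu)^{\pm1}\right|.$$
The sum is over the feet which do not belong to $\alpha$, with sign $+$ for those
outside the annulus and $-$ for those inside. The chain contributes
$O(jD/R_\alpha)=O(\lambda_\alpha^3)$ to $W$. Up to sign, a neighbor $\beta$
contributes
$$\Re\sum_{q\geq1}\left(\frac z{R_\beta}\right)^{\pm q}
\frac{2\tau_\beta}q\sum_n(1+s_n)e^{\mp q\zeta_n}\omega^{\mp qn},$$
where $s_n$, $\zeta_n$ and $\omega$ are those of $\beta$. (For upper feet,
$\zeta_n$ is changed by $O(\lambda_\beta^3)$.)

Let $q_0=\min(m_\alpha,m_\beta)/2$. For $q<q_0$, expand the inner sum in
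$(s,\zeta)$. The constant term vanishes. By \eqref{eq-box} and point 2 of lemma
\ref{lemma-rings}, the linear term contributes $O(\lambda_\beta)$ to the
coefficient of $(z/R_\beta)^{\pm q}$, and the remainder contributes less.
The terms with $q\geq q_0$ add up to
$O(e^{-q_0|t_\alpha-t_\beta|/2})=O(e^{-\bar t_\alpha-\bar t_\beta})$, because
$q_0\geq4(j+1)$ and
$|\bar t_\alpha-\bar t_\beta|\geq\max(\bar t_\alpha,\bar t_\beta)/(j+1)$.

The numbers $|\bar t_\alpha-\bar t_\beta|$ are non-zero multiples of
$1000\Lambda$, each occurring a bounded number of times. So by point 3 of lemma
\ref{lemma-rings},
$$\sum_\beta\lambda_\beta e^{-q|t_\alpha-t_\beta|}\leq
\lambda_\alpha\sum_\beta e^{-q|\bar t_\alpha-\bar t_\beta|/2}
=O(\lambda_\alpha D^{-q}).$$
Hence the function $W$ of the upper sheet minus that of the lower sheet is
$V+O(\lambda_\alpha^3)$, where
$$V=\Re\sum_{1\leq|q|<m_\alpha/2}V_q\left(\frac z{R_\alpha}\right)^q,\qquad
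V_q=O(\lambda_\alpha D^{-|q|}).$$

We now compute $E_n$ and $G_n$ with \eqref{eq-means} and \eqref{eq-force}. The
error terms of these formulas, and the replacement of $|\sigma|$ by $\tau$,
contribute $O^*(1/R_\alpha)$. Replacing $p'_n$ by $p_n$ costs
$O^*(\lambda_\alpha^3)$. What remains is $E_n^0+2p_n\partial_zV(p_n)/(4\tau_\alpha)$
and $G_n^0+V(p_n)/(4\tau_\alpha)$. Expanding at $X_\alpha=0$, we obtain
$$(\Re E,\Im E,G)=\boM_\alpha X_\alpha
+\frac1{4\tau_\alpha}\left(r\partial_rV,-\partial_\vartheta V,V\right)
(R_\alpha\omega^n)+O^*(\lambda_\alpha^2),$$
where $z=re^{i\vartheta}$. The middle term is a combination of the sequences
$(\pm q,-iq,1)\,\omega^{qn}$ and their conjugates, with coefficients
$O(\lambda_\alpha D^{-q}/\tau_\alpha)$. By lemma \ref{lemma-matrix}, every Fourier
coefficient of the new value of $X_\alpha$ is
$$O\left(\frac{\lambda_\alpha}{Dm_\alpha\tau_\alpha}\right)+O^*(\lambda_\alpha^2)
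=o(1)\,\eps^{-k}\lambda_\alpha.$$
So this value satisfies \eqref{eq-box}.
\cqfd
\end{itemize}

\subsection{Embeddedness and ends}
We now have a minimal immersion $(\Pi,u)$ of $\Sigma$. Let $M$ be its image. It
remains to check that $M$ has the properties listed in theorem \ref{th3}.
\begin{itemize}
\item {\em Each sheet is a graph.}

By \eqref{eq-near-neck}, each neck, scaled by $1/\tau$, is smoothly close to the
catenoid $w\mapsto(w+1/\overline w,2\log|w|)$. So it contains one closed curve on
which $|a|=|b|$, that is, on which the tangent plane is vertical. We call it the
{\em waist}. Its projection bounds a strictly convex disk, which we call a
{\em hole}.

Cut $\Sigma$ along the waists. Inside the piece contained in $\C_j$ we have
$|b|<|a|$, so $\Pi_j$ has positive Jacobian $|a|^4-|b|^4$. By \eqref{eq-Pi},
$\Pi_j(z)=z+O(\log|z|)$ at infinity. By degree theory, the number of preimages of a
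point not on the boundary of a hole is one minus the number of holes of levels
$j-1$ and $j$ which contain it. So these holes are disjoint. Their closures are
disjoint too, since $\Pi_j$ covers a collar around each. The piece is therefore the
graph of a function $g_j$ on the complement of these holes.

\item {\em We have $g_j<g_{j+1}$ on arbitrarily large circles.}

If $j$ and $j+1$ are in $J^0$, then by \eqref{eq-first-line},
$g_{j+1}-g_j=h_j+2(c_{j+1}-c_j)\log|z/D|+O(1)$ near infinity, which is positive.

If $j\in J^+$, take the circles $\log|z|=10j\eps^{-k}\Lambda$, $k\geq1$. By lemma
\ref{lemma-rings}, they are far from all the rings of the two sheets, which carry
there the lines $L_{k+j}$ and $L_{k+j+1}$. So $g_j$ and $g_{j+1}$ are within
$\Lambda/10$ of $H_{k+j}$ and $H_{k+j+1}$, and the claim follows.

In particular $g_1\to+\infty$ along the circles $\log|z|=10\eps^{-k}\Lambda$.
On these circles $g_0$ is bounded above if $0\in J^0$, since $c_0\leq0$, and tends
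to $-\infty$ if $0\in J^-$. This settles $j=0$. The cases involving $J^-$ are
symmetric.

\item {\em $M$ is embedded.}

We prove by induction on $l-j\geq1$ that $g_j<g_l$ wherever both are defined,
except on the waists of level $j$ when $l=j+1$. This holds on arbitrarily large
circles. For $l=j+1$ this is the previous point. For $l>j+1$, use the induction
hypothesis and a circle which misses the holes of the sheets $j,\cdots,l$; their
diameters have finite sum. For $l>j+1$ it also holds on the waists of levels $j$
and $l-1$, by induction, since there $g_j=g_{j+1}$ or $g_l=g_{l-1}$.

Suppose the claim fails, and minimize $g_l-g_j$ inside one of these circles,
large enough. By the strong maximum principle, the minimum is attained at a point
$x$ on the boundary of a hole of level $j-1$ or $l$, and of no hole of level $j$ or
$l-1$. At the boundary of a hole of level $j-1$, the graph of $g_j$ is close to the
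upper half of a catenoid. So $g_j$ has infinite positive slope in the directions
pointing out of the hole. In the two tangent directions its slope is close to
$1$, because the vertical tangent plane cuts the surface along two curves tangent
to the asymptotic directions. The same holds for $-g_l$ at a hole of level $l$.

If $x$ lies on two such holes, some direction enters neither. If it lies on only
one, then the other function is smooth at $x$, and we choose one of the two
tangent directions. In both cases we find a direction in which $g_l-g_j$
decreases, a contradiction.

\item {\em $M$ is proper.}

Each graph is proper. By \eqref{eq-u} and \eqref{eq-Pi}, $g_j-H_j\to0$ on compact
sets as $|j|\to\infty$, because the feet of $\C_j$ go to infinity. Since
$|H_j|\to\infty$, a ball meets only finitely many of the graphs.

\item {\em $M$ has the required ends.}

A sheet $\C_j$ with $j\in J^0$ has finitely many feet, so it gives an annular
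end, with logarithmic growth $2c_j$ by \eqref{eq-u}. If $J^+=\emptyset$, these ends
accumulate at the top end. The union of the sheets above a given level has genus
zero if $N=1$, and infinite genus if $N=2$.

If $J^+\neq\emptyset$, the union of the sheets $j\geq1$ is cut off by the $N$
waists of level $0$. A compact set meets only finitely many of these sheets, and
any two consecutive ones are joined by rings of arbitrarily large radius. So this
union has exactly one end, which has infinite genus. The bottom end is treated
in the same way.

\item {\em In kind A, the curvature is bounded.}

The Gaussian curvature is $-4|ab'-a'b|^2(|a|^2+|b|^2)^{-4}$. In kind A the numbers
$|\sigma_\nu|$ are bounded below. So $\psi$ and, by Cauchy's estimate, $\psi'$ are
uniformly bounded on $\Sigma$, while $a$ is close to $1$.
\cqfd
\end{itemize}

\appendix
\section{The matrix of a ring}
\label{appendixA}
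We prove lemma \ref{lemma-matrix}. Write $\zeta_n=x_n+iy_n$,
$\Lambda_\alpha=\log(R_\alpha/\tau_\alpha)$ and $z=\omega^{n'-n}$. The differentials
at $X_\alpha=0$ are
\begin{eqnarray*}
dE_n^0&=&\sum_{n'\neq n}\left(\frac{s_{n'}}{1-z}
+\frac{z(\zeta_{n'}-\zeta_n)}{(1-z)^2}\right),\\
dG_n^0&=&\sum_{n'\neq n}\left(s_{n'}\log|1-z|-\Re\frac{\zeta_{n'}}{1-z}\right)
-x_n+(1-\Lambda_\alpha)s_n.
\end{eqnarray*}
(The other terms in $\zeta_n$ cancel because $E_n^0=0$.) These are convolution
operators, so we study each mode $(s_n,x_n,y_n)=(s,x,y)\,\omega^{qn}$ separately.

\medskip

For $q=0$, the symmetry $n\mapsto-n$ removes $y$ and $\Im E$. What is left is
$$(s,x)\mapsto\left(\frac{m-1}2s,\;
-\frac{m+1}2x+(\log m+1-\Lambda_\alpha)s\right),$$
whose inverse is $O^*(1)$.

\medskip

Let $1\leq q\leq m-1$. Put $A=\frac m2-q$ and $B=\frac12q(m-q)$. With sums over the
$m$-th roots of unity $z\neq1$, we have
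$$\sum\frac{z^q}{1-z}=-A-\frac12,\qquad\sum\frac{z(z^q-1)}{(1-z)^2}=B.$$
Both identities follow by induction on $q$. Note also that
$\Re\frac1{1-z}=\frac12$ and that $\frac z{(1-z)^2}$ is real. Let
$S=-\sum z^q\log|1-z|$. The Fourier series of $\log|1-z|$ gives
\begin{eqnarray*}
S&=&\lim_{l\to\infty}\left(\frac12\sum_{n=0}^{l-1}
\left(\frac1{n+q/m}+\frac1{n+1-q/m}\right)-\sum_{n=1}^{lm}\frac1n\right)\\
&=&\frac{m^2}{4B}-\log m+O(1),
\end{eqnarray*}
the main term coming from $n=0$. On the mode $q$, the equation
$\boM_\alpha(s,x,y)=(e_1,e_2,e_3)$ reads
$$Bx-\frac s2=e_1,\qquad By+iAs=e_2,\qquad
-\frac x2+iAy-(\Lambda_\alpha-1+S)s=e_3.$$
Eliminating $x$ and $y$ gives
$$-Ks=e_3+\frac{e_1}{2B}-\frac{iAe_2}B,\qquad
K=\Lambda_\alpha-1+S-\frac{A^2}B+\frac1{4B}.$$
Since $A^2=\frac{m^2}4-2B$, the two large terms $S$ and $A^2/B$ cancel to leading
order, and
$$K=\Lambda_\alpha-\log m+O(1).$$
So $K\geq1$ for $D$ large. As $|A|\leq B$ and $B\geq\frac12$, the inverse is bounded
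on each non-zero mode. This proves the first statement.

Finally, let $q<m/2$ and $(e_1,e_2,e_3)=(\pm q,-iq,1)$. Then
$$-Ks=1\pm\frac1{m-q}-\frac{m-2q}{m-q}=\frac{q\pm1}{m-q},$$
so $|s|\leq4q/m$. Since $B\geq qm/4$, the first two equations give
$x,y=O(1/m)$.
\cqfd

\end{document}
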